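# Extinction in the fast diffusion equation without radial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of $u_t=\Delta u^m$ in $\mathbb R^N$, with $0<m<(N-2)/N$ and sufficiently decaying data, vanish in finite time. Galaktionov and Peletier proved that radial solutions do so like King's anomalous self-similar solution. We prove that this holds for all solutions, without symmetry, if and only if $m\ge (N-2)/(N+2)$. The convergence is uniform in relative error and has a power rate. For smaller $m$ we prove that King's solution is still stable under non-radial perturbations, and we construct solutions that concentrate at any prescribed number of points.

## 1. Introduction

Let $N\ge3$ and consider nonnegative solutions of
$$u_t=\Delta u^m\quad\text{in }\mathbb R^N,\qquad 0<m<m_c:=\frac{N-2}{N}.\tag{1.1}$$
Put $m_s=\frac{N-2}{N+2}$, $\mu=\frac1{1-m}$ and $p_*=\frac{N(1-m)}2$.

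King [K] found, and Peletier and Zhang [PZ] constructed rigorously, a self-similar solution with non-explicit ("anomalous") exponents; see also [V, §7.2]. There are a unique $\beta=\beta(N,m)$ and a smooth positive radial function $f$, with $f(y)\sim c|y|^{-(N-2)/m}$ at infinity, such that
$$U_{T,\lambda,\xi}(x,t)=\lambda^{-2\mu}(T-t)^{\alpha}f\Big(\frac{(x-\xi)(T-t)^\beta}{\lambda}\Big),\qquad \alpha=\mu(1+2\beta),$$
solves (1.1). The sign of $\beta$ is that of $m-m_s$. We call these functions *King solutions*. The basic question is whether they describe the extinction of general solutions.

**Previous results.**

- Galaktionov and Peletier [GP] proved convergence to a King solution for radial data with sufficiently fast decay.
- Del Pino and Sáez [dPS] removed radial symmetry for the single exponent $m=m_s$, where (1.1) is the Yamabe flow, $\beta=0$ and $f$ is explicit. They proved uniform convergence in relative error for continuous data that are $O(|x|^{-N-2})$. For sharp rates at this exponent see [KY].
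- Data with tails of order $|x|^{-2\mu}$ can behave differently and approach Barenblatt solutions [DS, BBDGV].

Iagar, Muñoz and Sánchez [IMS], who construct analogues of King's solution for an equation with a source, point out that radial symmetry has been removed only for $m=m_s$. The non-radial problem for $m\ne m_s$ is stated as open in [IS].

**New results.** Let $\mathcal X$ be the set of nonnegative, nonzero elements of the closure of $L^\infty_c(\mathbb R^N)$ in the weak space $L^{p_*,\infty}$. It contains all such data in $L^{p_*}$, and all bounded ones that are $o(|x|^{-2\mu})$.

Say that a solution $u$ with extinction time $T$ is *asymptotic to a King solution* if, for some $\lambda>0$ and $\xi\in\mathbb R^N$,
$$\Big\|\frac{u(t)}{U_{T,\lambda,\xi}(t)}-1\Big\|_{L^\infty(\mathbb R^N)}=O\big((T-t)^{\delta}\big)\quad\text{as }t\uparrow T.\tag{1.2}$$
Here $\delta=\delta(N,m)>0$ is fixed in Corollary 3.4.

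**Theorem 1 (universality).** *Let $m_s<m<m_c$. Every solution with data in $\mathcal X$ is asymptotic to a King solution.*

In particular $\|u(t)\|_\infty\sim c(T-t)^\alpha$ and $\|u(t)\|_1\sim c'(T-t)^{\alpha-N\beta}$. The Barenblatt solutions show that $\mathcal X$ cannot be enlarged to all nonnegative data in $L^{p_*,\infty}$.

**Theorem 2 (stability).** *Let $0<m<m_c$. The data whose solutions are asymptotic to a King solution form an open subset of $\mathcal X$ that contains all radial data.*

**Theorem 3 (failure of universality).** *Let $0<m<m_s$ and $n\ge2$. There are a solution with data in $C_c^\infty$, distinct points $\xi^1,\dots,\xi^n$, and $\lambda,\delta'>0$ such that, uniformly in $\mathbb R^N$,*
$$u^m=\big(1+O((T-t)^{\delta'})\big)\sum_{i=1}^nU_{T,\lambda,\xi^i}^m\quad\text{as }t\uparrow T.$$

Since $\beta<0$ in Theorem 3, this solution concentrates at $n$ points. The case $m=m_s$ is covered by [dPS] together with Lemma 2.2 and Corollary 3.4. Hence:

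**Corollary.** *All solutions with data in $\mathcal X$ are asymptotic to King solutions if and only if $m_s\le m<m_c$.*

We do not classify all possible behaviours for $m<m_s$, and we do not optimize $\delta$.

**Method.** We work with the Newtonian potential of $u$. Section 3 proves nonlinear stability of King solutions, in a form that tolerates small errors at discrete times. For $m>m_s$, Section 4 shows that every solution spreads and becomes almost radial.

The main difficulty is that intersection comparison, the tool of [GP], needs exact symmetry, and errors in the extinction time are amplified by the flow. In Section 5 we transfer the non-radial error to the comparison function, so that the intersection pattern is preserved exactly. Stability and a shooting argument keep the comparison function close to a King solution.

## 2. Potentials

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
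$$\omega=\langle x\rangle^{2-N},\qquad a=2m\mu=2\mu-2,\qquad b=N-2-a,\qquad \kappa=\tfrac{N-2}m-N .$$
Then $a,b,\kappa>0$, $\omega^{1/m}=\langle x\rangle^{-N-\kappa}$ and $\omega^{1/m-1}=\langle x\rangle^{-2-\kappa}$. Let $S_tg$ be the solution with data $g$, and let $T(g)$ be its extinction time. We use the following known facts.

- **(F1)** $S_t$ is defined on nonnegative $L^1_{loc}$ data, obeys the comparison principle, is an $L^1$ contraction, and commutes with increasing limits of data [HP].
- **(F2)** $t^{-\mu}S_tg$ is nonincreasing in $t$ [BC].
- **(F3)** Locally bounded solutions satisfy interior Hölder estimates that depend only on the local supremum. They are smooth where positive [DGV].
- **(F4)** $T(g)\le C\|g\|_{p_*,\infty}^{1-m}$, and $\|S_1g\|_\infty\le C\|g\|_p^{p/(p-p_*)}$ for $p>p_*$ [V].

Let $\mathcal N=(-\Delta)^{-1}$. The function $\langle x\rangle^{-\gamma}$ is superharmonic for $0\le\gamma\le N-2$, and
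$$\mathcal N\langle x\rangle^{-\gamma-2}\le C\langle x\rangle^{-\min(\gamma,N-2)}\qquad(0<\gamma\ne N-2).\tag{2.1}$$
Also, for some $c>0$ and all $R\geq1$,
$$\mathcal N\big(\omega^{1/m}1_{\{|x|<1/R\}\cup\{|x|>R\}}\big)\le CR^{-c}\omega .\tag{2.2}$$

Let $\mathcal D$ be the set of $g\not\equiv0$ with $0\le g\le C\omega^{1/m}$ for some $C$. For such $g$ we have $\mathcal Ng\asymp\omega$. Define the metric
$$d(g_1,g_2)=\|\log(\mathcal Ng_1/\mathcal Ng_2)\|_\infty .$$
It is invariant under translations, dilations and multiplication by constants. By (2.2), $L^1_{loc}$ convergence under a common bound $C\omega^{1/m}$ implies uniform convergence of $\mathcal Ng/\omega$. It therefore implies convergence in $d$ when the limit is nonzero.

Let $g\in\mathcal D$, $u=S_tg$ and $W=\mathcal Nu$. By comparison, $u\le C\omega^{1/m}$. The function $W(t)-W(t')-\int_t^{t'}u^m$ is harmonic and vanishes at infinity, so
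$$W_t=-u^m=-(-\Delta W)^m.\tag{2.3}$$
Combining this with (F2), as in the Green function method surveyed in [BF], gives
$$\Big(1+\frac ht\Big)^{-m\mu}\frac{W(t)-W(t+h)}h\le u^m(t)\le\Big(1-\frac ht\Big)^{-m\mu}\frac{W(t-h)-W(t)}h.\tag{2.4}$$
Here $h>0$ on the left and $0<h<t$ on the right. Taking $h=T-t$ on the left shows that $u$ is positive, hence smooth, for $0<t<T$.

Sub- and supersolutions of (2.3) are understood to be continuous, classical after the initial time, superharmonic in $x$, and to tend to zero uniformly as $|x|\to\infty$.

**Lemma 2.1.** *On $\mathbb R^N$ or on a half-space, a subsolution $Z_1$ and a supersolution $Z_2$ that are ordered on the parabolic boundary remain ordered.*

*Proof.* At a positive maximum of $Z_1-Z_2-\varepsilon t$ we would have $-\Delta Z_1\ge-\Delta Z_2$, and hence $\varepsilon\le\partial_t(Z_1-Z_2)\le0$. ∎

We use three consequences.

- **(C1)** If the potentials of two solutions differ initially by at most a $C^2$ superharmonic function vanishing at infinity, they do so at all times.
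- **(C2)** We have $S_t(kg)=kS_{k^{m-1}t}\,g$. Hence $\mathcal Ng_1\le k\mathcal Ng_2$ implies $\mathcal NS_tg_1\le k\mathcal NS_{k^{m-1}t}\,g_2$ and $T(g_1)\le k^{1-m}T(g_2)$. In particular $|\log (T(g_1)/T(g_2))|\le d(g_1,g_2)$.
- **(C3)** Convex combinations and spherical means of solutions of (2.3) are supersolutions, by Jensen's inequality. In particular the spherical mean $\bar g$ about any point satisfies $T(\bar g)\le T(g)$.

**Lemma 2.2.** *If $u_0\in\mathcal X$ and $0<t<T(u_0)$, then $S_tu_0\in\mathcal D$, and $S_t$ is continuous at $u_0$ from $\mathcal X$ to $(\mathcal D,d)$.*

*Proof.* Given $0<s<t$, define $\varepsilon$ by $(1-\varepsilon)^{1-m}t=s$. For nonnegative $g,h\in L_c^\infty$, (C3) gives
$$\mathcal NS_t(g+h)\le(1-\varepsilon)\mathcal NS_t\tfrac{g}{1-\varepsilon}+\varepsilon\mathcal NS_t\tfrac h\varepsilon .$$
The first term equals $\mathcal NS_sg$. The second vanishes by (F4) if $h$ is small. By monotone convergence, for all nonnegative $g,h\in L^{p_*,\infty}$,
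$$\mathcal NS_t(g+h)\le\mathcal NS_sg\quad\text{if }\|h\|_{p_*,\infty}\le c(s,t).\tag{2.5}$$
Write $u_0=g+h$ with $0\le g\in L^\infty_c$ and $h\geq0$ small. Then $\mathcal NS_{t/2}u_0\le\mathcal Ng\le C\omega$. Applying (2.4) to truncations of $u_0$ gives $(S_tu_0)^m\le C\omega$.

If $g_j\to u_0$, apply (2.5) with $h=|g_j-u_0|$. For each small $s>0$ and all large $j$ we obtain $\mathcal NS_{t+s}u_0\le\mathcal NS_tg_j\le\mathcal NS_{t-s}u_0$. Continuity now follows from (2.3). ∎

From now on all data lie in $\mathcal D$.

## 3. Nonlinear stability

In this section $0<m<m_c$, and constants depend only on $N$ and $m$ unless indicated. For $P=(\theta,\ell,\xi)$ define the *profile*
$$\phi_P(x)=(\theta/\ell^2)^\mu f((x-\xi)/\ell).$$
Thus $U_{T,\lambda,\xi}(t)=\phi_{T-t,\lambda(T-t)^{-\beta},\xi}$ and $T(\phi_P)=\theta$. The flow preserves $\xi$ and $\lambda=\ell\theta^\beta$.

Put $F=f^m$, $G=\mathcal Nf$, $\Lambda=aG+y\cdot\nabla G$ and $\nu=\alpha-2\beta=\mu+a\beta$. Then $\mathcal N\phi_P=\theta^\mu\ell^{-a}G((x-\xi)/\ell)$, and (2.3) gives
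$$F=\mu G+\beta\Lambda.\tag{3.1}$$
Since $G$ is radial, $|\nabla^jG|\le C\langle y\rangle^{2-N-j}$ for $j\le2$. So $P\mapsto\mathcal N\phi_P/\omega$ is $C^1$ into $L^\infty$, and King solutions satisfy $|\partial_tU^m|\le CU^m/(T-t)$. The derivatives of $\mathcal N\phi_P$ at $P=(1,1,0)$ span
$$\mathcal E=\operatorname{span}\{F,\Lambda,\partial_1G,\dots,\partial_NG\}.$$

### The linearized equation

The linearization of (2.3) at $U=U_{1,1,0}$ is $z_t=mU^{m-1}\Delta z$. Set $z=(1-t)^\nu\zeta(y,\tau)$, with $y=x(1-t)^\beta$ and $\tau=-\log(1-t)$. Then
$$\zeta_\tau=(\nu-A)\zeta,\qquad A=-D\Delta-\beta y\cdot\nabla,\qquad D=mf^{m-1}\asymp\langle y\rangle^{2+\kappa}.$$
With $r=|y|$, the weight $p(r)=\exp\int_0^r\beta s/D(s)\,ds$ is bounded above and below by positive constants, and $A=-\frac Dp\nabla\cdot(p\nabla)$. So $A$ is positive and self-adjoint on $H=L^2(pD^{-1}dy)$, with form domain $\dot H^1$. Its resolvent is compact by Hardy's inequality and Rellich's theorem.

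Differentiating the King solutions in their parameters gives
$$AF=(\nu-1)F,\qquad A\Lambda=\nu\Lambda,\qquad A\partial_iG=(\nu+\beta)\partial_iG.\tag{3.2}$$

**Lemma 3.1.** *There is $\gamma_0>0$ such that $A\ge\nu+\gamma_0$ on $\mathcal E^\perp$. There is an integer $j$ such that $|A^{-j}\zeta|\le C\|\zeta\|_H\,\omega$ for all $\zeta\in H$.*

*Proof.* The Green function of $-\nabla\cdot(p\nabla)$ is at most $C|y-y'|^{2-N}$ [LSW]. Hence $|A^{-1}\zeta|\le C\mathcal N(\langle y\rangle^{-2-\kappa}|\zeta|)$. The operator $A^{-1}$ maps $H$ into $L^{2N/(N-2)}$. Finitely many further applications reach $L^\infty$, by the Hardy–Littlewood–Sobolev and Hölder inequalities. Finitely many more reach the bound $C\omega$, by (2.1). This proves the second claim.

For the first claim it suffices to show that every eigenfunction with eigenvalue at most $\nu$ lies in $\mathcal E$. Decompose into spherical harmonics.

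*Degree 0.* The function $F>0$ is the ground state. By Sturm's theorem, $\Lambda$ is the second radial eigenfunction if it changes sign exactly once. Put $g(s)=e^{as}G(e^s)$, so that $g'=r^a\Lambda$ with $r=e^s$. By (3.1),
$$g''+(b-a)g'-abg+(\mu g+\beta g')_+^{1/m}=0,$$
and $(g,g')\to0$ as $s\to\pm\infty$. Let $g_*$ be the positive equilibrium. Critical points of $g$ are strict maxima above $g_*$ or strict minima below $g_*$, and the first one is a maximum.

Suppose there is a second one, $s_2$. The arc $\{(g,g')(s):s\le s_2\}$ and the segment $[0,g(s_2)]\times\{0\}$ form a Jordan curve. After $s_2$ the orbit enters its interior. It cannot leave, because the vector field points inward on the segment. The interior meets $\{g<g(s_2)\}$ only where $g'>0$. This contradicts $g\to0$.

*Degree 1.* Since $G'<0$, the ground states are the $\partial_iG$. By min–max, the second eigenvalue of degree 1 is strictly larger than the second eigenvalue of degree 0, which is $\nu$.

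*Degree at least 2.* Positivity of $A$ gives $\nu>1$. Then (3.2) gives $(r^{N-1}pF')'<0$, so $f$ is decreasing. Hence
$$k(r):=-G'(r)/r=r^{-N}\int_0^rs^{N-1}f(s)\,ds$$
satisfies $k>0$ and $k'<0$. The last identity in (3.2) reads
$$-D\big(k''+\tfrac{N+1}rk'\big)-\beta rk'=(\nu+2\beta)k.$$
Therefore
$$A(y_1y_2k)=y_1y_2\big(\nu k-2Dk'/r\big).$$
Let $y_1y_2h(r)$, with $h\ge0$, be a ground state of degree 2, with eigenvalue $\nu_2$. Since $y_1y_2k\in\dot H^1$, testing gives
$$(\nu_2-\nu)\int y_1^2y_2^2\,hk\,\frac pD=-2\int y_1^2y_2^2\,h\,\frac{k'}r\,p>0 .$$
Higher degrees have larger eigenvalues. ∎

### A contraction step

For $P=(\theta,\ell,\xi)$ and $P'=(\theta',\ell',\xi')$ put
$$|P'-P|_P=|\log(\theta'/\theta)|+|\log(\ell'/\ell)|+|\xi'-\xi|/\ell .$$

**Proposition 3.2.** *Let $d(g,\phi_P)\le\varepsilon$.*

*(a) Let $K\subset(0,1)$ be compact. If $\varepsilon\le\varepsilon_K$ and $t/\theta\in K$, then $|S_tg/S_t\phi_P-1|\le C_K\sqrt\varepsilon$.*

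*(b) There are $\varrho\in(0,\frac14)$ and $C$ such that, if $\varepsilon$ is small enough, some $P'$ with $|P'-P|_P\le C\varepsilon$ satisfies*
$$d(S_tg,S_t\phi_{P'})\le\varepsilon/2\quad\text{whenever }\varrho/2\le1-t/\theta\le2\varrho .$$
*If $g$ is radial and $\xi=0$, one can take $\xi'=0$.*

*Proof.* By the symmetries of (1.1), assume $P=(1,1,0)$. Let $U=U_{1,1,0}$ and $W_*=\mathcal NU$.

(a) By (C2), $|\mathcal NS_tg/W_*-1|\le C\varepsilon$ on compact subsets of $[0,1)$. Apply (2.4) with $h=\sqrt\varepsilon$.

(b) We argue by compactness. Let $d(g_j,f)\le\varepsilon_j\to0$, $u_j=S_tg_j$ and $z_j=(\mathcal Nu_j-W_*)/\varepsilon_j$. It suffices to prove the conclusion along a subsequence, with $\varrho$ and $C$ independent of the sequence.

By (C1), $|z_j|\le2G$. Moreover $\partial_tz_j=D_j\Delta z_j$, where $D_j=(u_j^m-U^m)/(u_j-U)$. By (a), $D_j/(mU^{m-1})\to1$ uniformly on $\mathbb R^N\times K$ for every compact $K\subset(0,1)$. By interior $W^{2,1}_p$ estimates, a subsequence of $z_j$ converges locally uniformly in $\mathbb R^N\times(0,1)$. The limit $z$ solves the linearized equation and satisfies $|z|\le2G$.

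Let $\zeta$ correspond to $z$. Test its equation against eigenfunctions of $A$ cut off at radius $R$. These lie in $\dot H^1$ and are $O(\omega)$, so the cutoff errors vanish as $R\to\infty$. Hence $\zeta(\tau)=e^{(\nu-A)\tau}\zeta_0$, where $\|\zeta_0\|_H\le2\|G\|_H$.

Split $\zeta=\zeta^\parallel+\zeta^\perp$ along $\mathcal E\oplus\mathcal E^\perp$, and split $z$ accordingly. Lemma 3.1 gives $|\zeta^\perp|\le Ce^{-\gamma_0\tau}G$ for $\tau\ge1$. We can therefore fix $\varrho$, independently of the sequence, so that
$$|z^\perp|\le W_*/4\quad\text{for }1-t\le2\varrho.\tag{3.3}$$
The function $z^\parallel$ is the derivative of $\mathcal NS_t\phi_P$ with respect to $P$ in a direction $\pi$ with $|\pi|\le C$. In the radial case $\pi$ has no translation component.

We next show that $(z_j-z)/\omega\to0$ uniformly on $\mathbb R^N\times[\frac12,1-\frac\varrho2]$. For $t\in[\frac14,1-\frac\varrho2]$, Lemma 3.1 gives $|A\zeta|\le C\omega$. Scaled elliptic estimates then give $|y\cdot\nabla\zeta|\le C\omega$, so $|z_t|\le C\omega$. Hence
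$$(\partial_t-D_j\Delta)(z_j-z)=\Big(\frac{D_j}{mU^{m-1}}-1\Big)z_t=o(1)\,\omega .$$
On $|x|\ge R\geq1$, the function $\Psi_R=|x|^{2-N}(2-(R/|x|)^\kappa)$ satisfies $-D_j\Delta\Psi_R\ge cR^\kappa\Psi_R$. For fixed $R$, the maximum principle and the convergence on $|x|=R$ give
$$|z_j-z|\le\big(Ce^{-cR^\kappa(t-1/4)}+o(1)\big)\Psi_R\quad\text{on }|x|\ge R.$$
Let $j\to\infty$ and then $R\to\infty$ to obtain the claimed convergence.

With $P_j'=P+\varepsilon_j\pi$, (3.3) now gives $d(S_tg_j,S_t\phi_{P'_j})\le(\frac14+o(1))\varepsilon_j$ on the required interval. ∎

### Orbits with errors

A *chain* is a finite or infinite sequence $\psi_k\in\mathcal D$, together with time steps $h_k$ such that
$$\tfrac23\varrho\le1-h_k/T_k\le\tfrac32\varrho,\qquad T_k:=T(\psi_k).$$
Its *errors* are $e_k=d(\psi_{k+1},S_{h_k}\psi_k)$.

**Lemma 3.3.** *There is $\varepsilon_*>0$ with the following property. Suppose a chain satisfies $d(\psi_0,\phi_{P_0})+\sum e_k\le\varepsilon\le\varepsilon_*$, and let $\lambda_0=\ell_0\theta_0^\beta$. Then there are points $\xi_k$, chosen successively, such that*
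$$d\big(\psi_k,U_{T_k,\lambda_0,\xi_k}(0)\big)\le C\varepsilon,\qquad|\xi_{k+1}-\xi_k|\le C\varepsilon\lambda_0T_k^{-\beta}.$$
*For a radial chain with $\xi_0=0$, all $\xi_k$ vanish.*

*If the chain is infinite and $e_k$ decays geometrically, then $d(\psi_k,U_{T_k,\lambda,\xi}(0))$ decays geometrically for some $\lambda$ and $\xi$. Here $\xi=\lim\xi_k$ if $\beta\le0$, and $\xi=0$ if $\beta>0$.*

*Proof.* Put $\varepsilon_0=d(\psi_0,\phi_{P_0})$ and $\varepsilon_{k+1}=\varepsilon_k/2+e_k$. Then $\sum\varepsilon_k\le2\varepsilon$.

Suppose $d(\psi_k,\phi_{P_k})\le\varepsilon_k$. By (C2), $|\log(\theta_k/T_k)|\le\varepsilon_k$, so Proposition 3.2(b) applies at $t=h_k$. Define $\phi_{P_{k+1}}=S_{h_k}\phi_{P_k'}$. Then $d(\psi_{k+1},\phi_{P_{k+1}})\le\varepsilon_{k+1}$. With $\lambda_k=\ell_k\theta_k^\beta$,
$$|\log(\lambda_{k+1}/\lambda_k)|+|\xi_{k+1}-\xi_k|/\ell_k\le C\varepsilon_k .$$
This proves the first part.

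If $e_k$ decays geometrically, so does $\varepsilon_k$, and $\lambda_k$ converges geometrically. Note that $\ell_k\asymp\lambda_0T_k^{-\beta}$ and $\varrho/2\le T_{k+1}/T_k\le2\varrho$. If $\beta\le0$, then $|\xi-\xi_k|/\ell_k\le C\sum_{j\ge k}\varepsilon_j$. If $\beta>0$, then
$$|\xi_k|/\ell_k\le|\xi_0|/\ell_k+C\sum_{j<k}\varepsilon_j(2\varrho)^{\beta(k-j)}.$$
Both bounds decay geometrically. ∎

**Corollary 3.4.** *If $d(g,\phi_P)\le\varepsilon_*$ for some $P$, then $S_tg$ satisfies (1.2), with $\delta=\delta(N,m)>0$.*

*Proof.* Apply Lemma 3.3 to $\psi_k=S_{(1-\varrho^k)T(g)}\,g$, whose errors vanish. Then apply Proposition 3.2(a) with $K=[1-\varrho,1-\varrho^2]$. ∎

## 4. Approximate symmetry and spreading

Fix a solution $u$ with data in $\mathcal D$, potential $W$ and extinction time $T$. Constants may now depend on $u$.

We first apply Aleksandrov's reflection method to $W$. The data are not compactly supported, so starting the planes requires an argument.

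**Lemma 4.1.** *There is $R_0$ such that, for $T/2\le t<T$,*
$$W(x,t)\ge W(x',t)\quad\text{whenever }|x'|\ge|x|+2R_0.\tag{4.1}$$

*Proof.* Let $|\mathbf e|=1$, $L\ge2$ and $\Pi=\{x\cdot\mathbf e<L\}$. A star denotes reflection in $\partial\Pi$. Let $\mathcal G$ be the Dirichlet Green operator of $\Pi$. On $\Pi$ put
$$g=(u^*-u)_+,\qquad w=((u^*)^m-u^m)_+,\qquad Z=\mathcal Gg .$$
Since $|x^*|\ge\max(|x|,L)$ in $\Pi$ and $u\le C\omega^{1/m}$,
$$g\le C(L+|x|)^{-N-\kappa},\qquad g\le\tfrac1m(u^*)^{1-m}w\le C(L+|x|)^{-2-\kappa}w.\tag{4.2}$$

Kato's inequality gives $g_t\le\Delta w$. So $Z(t+h)-Z(t)+\int_t^{t+h}w$ is subharmonic. It vanishes on $\partial\Pi$ and at infinity, so it is nonpositive. Thus $Z$ is nonincreasing in time and $\int_t^{t+h}w\le Z(t)$. It follows that
$$hZ(t+h)\le\mathcal G\int_t^{t+h}g\le C\,\mathcal G\big[(L+|x|)^{-2-\kappa}Z(t)\big].\tag{4.3}$$

Write $x=L(\mathbf e+y)$ and $s=-y\cdot\mathbf e>0$, so that $L+|x|\asymp L\langle y\rangle$. In these variables the Green function is at most $Cs|y-y'|^{1-N}$. The first bound in (4.2) therefore gives
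$$Z(T/4)\le CL^{2-N-\kappa}s\langle y\rangle^{1-N}.$$
For radial $\Phi$ we have $\Delta(s\Phi)=s(\Phi''+\frac{N+1}r\Phi')$. By (2.1) in dimension $N+2$, each use of (4.3) improves a bound by $s\langle y\rangle^{-\gamma}$ to a bound by $Cs\langle y\rangle^{-\min(\gamma+\kappa/2,N)}$, with $C$ independent of $L$ and $\mathbf e$. After a fixed number of steps,
$$Z(T/2)\le CL^{2-N-\kappa}s\langle y\rangle^{-N}.$$

For large $L$ we have $u-u^*\ge c$ on $\{|x|<1\}$ at time $T/2$. The explicit Green function then gives $\mathcal G(u-u^*)_+\ge cL^{2-N}s\langle y\rangle^{-N}$. Hence there is $R_0$ such that $W-W^*=\mathcal G(u-u^*)\ge0$ in $\Pi$ at time $T/2$, for all $\mathbf e$ and all $L\ge R_0$. By Lemma 2.1 this persists.

Finally, the plane bisecting $x$ and $x'$ lies at distance at least $(|x'|-|x|)/2$ from the origin. This gives (4.1). ∎

The next proof combines a convexity argument of Berryman–Holland type [BH] with a Pohozaev identity.

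**Lemma 4.2.** *Let $m_s<m<m_c$ and $\theta=T-t$. As $t\uparrow T$,*
$$u\le C\theta^\mu\langle x\rangle^{-a-2},\qquad W\le C\theta^\mu\langle x\rangle^{-a},\tag{4.4}$$
$$\|u(t)\|_\infty+\|W(t)\|_\infty=o(\theta^\mu).\tag{4.5}$$

*Proof.* Put
$$v=u^m,\qquad I=\int|\nabla W|^2,\qquad J=\int uv=\int\nabla W\cdot\nabla v,\qquad E=\int|\nabla v|^2 .$$
Then $I'=-2J$, and $J$ is locally absolutely continuous with $J'=-(1+m)E$. The cutoff errors in the latter identity vanish because $v\le C\omega$.

Since $J^2\le IE$, the function $I^{(1-m)/2}$ is convex. It vanishes at $T$, so $\theta^{-2\mu}I$ is nonincreasing. Also $2\theta J(t-\theta)\le I(t-2\theta)$. As $m>m_s$ means $1+m>p_*$, (F4) and scaling give, for some $c>0$,
$$\theta^{-\mu}\|u(t)\|_\infty\le C\big(\theta^{-2\mu}I(t-2\theta)\big)^{c}\le C.\tag{4.6}$$

Let $|x|=r\ge4R_0$. By (4.1), $W(\cdot,t)\ge W(x,t)$ on $B_{r/2}$. Superharmonicity then gives $W(\cdot,t)\ge cW(x,t)G(\cdot/r)$ everywhere. The right side is the potential of a profile with extinction time $(cW(x,t)r^a)^{1-m}$. By (C2), $W(x,t)\le C\theta^\mu r^{-a}$. Together with (2.4), (4.6) and (2.1), this proves (4.4).

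Suppose that $\theta^{-2\mu}I$ has a positive limit. The function $X=x\cdot\nabla W$ is $O(\omega)$ and satisfies $-\Delta X=\nabla\cdot(xu)-(N-2)u$. Since $m>m_s$ also means $2a+2>N$, (4.4) gives
$$\|\nabla X\|_2^2\le C(\|xu\|_2^2+I)\le C(\theta^{2\mu}+I)\le CI .$$
Integration by parts gives
$$\int\nabla v\cdot\nabla X=\Big(2-\frac N{1+m}\Big)J,\qquad\int\nabla W\cdot\nabla X=\frac{2-N}2I.$$
Hence
$$\int\nabla\big(v-\tfrac JIW\big)\cdot\nabla X=\Big(\frac{N+2}2-\frac N{1+m}\Big)J.$$
The coefficient is nonzero because $m\ne m_s$. By Cauchy–Schwarz, $E-J^2/I\ge cJ^2/I$. So $I^\gamma$ is convex near $T$ for some $0<\gamma<(1-m)/2$. This forces $I\le C\theta^{1/\gamma}=o(\theta^{2\mu})$, a contradiction.

Thus $\theta^{-2\mu}I\to0$. Now (4.6) gives (4.5) for $u$, and (4.4) with (2.1) gives it for $W$. ∎

Fix $x_0$ with $|x_0|\le2R_0$. Let $r=|x-x_0|$, and let a bar denote the spherical mean about $x_0$.

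**Lemma 4.3.** *Let $m_s<m<m_c$. There are $C,\delta_0>0$, independent of $x_0$, such that for $t$ near $T$, $\theta=T-t$ and $h=(1-\varrho)\theta$,*
$$|\bar u(t+h)-S_h\bar u(t)|\le C\theta^\mu r^{-a-2-\delta_0}\quad\text{for }r\ge1.$$

*Proof.* For large $r$, (4.1) and superharmonicity give
$$\max_{\partial B_r(x_0)}W\le\min_{\partial B_{r-6R_0}(x_0)}W\le(1-6R_0/r)^{2-N}\min_{\partial B_r(x_0)}W .$$
So $|W(t)-\bar W(t)|\le C\theta^\mu\langle x\rangle^{-a-\delta_1}$, where $\delta_1=\min(1,b)$. By (C1), the potentials of $S_su(t)$ and $S_s\bar u(t)$ differ by at most this bound for all $s\geq0$. By comparison, both solutions stay below $C\theta^\mu\langle x\rangle^{-a-2}$.

Rescale space by $r$, time by $\theta$, and the solutions by $\theta^{-\mu}r^{a+2}$. We obtain two uniformly bounded solutions of (1.1) on a fixed annulus. By (F3), their difference at time $1-\varrho$ is bounded in $C^\gamma$ on a smaller annulus. It is also the Laplacian of a function of size $O(r^{-\delta_1})$. Mollifying at scale $\varepsilon$ bounds it by $C(\varepsilon^\gamma+\varepsilon^{-2}r^{-\delta_1})$. Optimize in $\varepsilon$ and take spherical means. ∎

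## 5. The sharp upper bound

A radial function has *type* $(+,-)$ if, for some $r_0\in[0,\infty]$, it is nonnegative for $r<r_0$ and nonpositive for $r>r_0$. Type $(-,+)$ is defined likewise. For radial solutions $u_1,u_2$ with data in $\mathcal D$, and $z=\mathcal N(u_1-u_2)$, we use two standard Sturmian facts.

- **(Z1)** The type of $u_1-u_2$ is preserved in time. While both solutions are positive, the number of sign changes of $z$ on $(0,\infty)$ does not increase. The same holds on $(\rho,\infty)$ as long as $z(\rho,t)\ne0$.
- **(Z2)** Suppose both solutions are positive and $z(\rho,t)\ne0$ on an open time interval. Then the number of zeros of $z$ in $[0,\rho]$ is finite and nonincreasing. It drops across every time at which there is a multiple zero, in particular a zero at $r=0$.

For (Z1), the maximum principle connects every nodal component to the parabolic boundary, and disjoint paths in the $(r,t)$-plane cannot exchange order. For $u_1-u_2$ one first approximates by smooth positive data. See [G].

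Fact (Z2) is the theorem of Chen and Poláčik [CP] for radial solutions of $z_t=\Delta z+cz$ with bounded $c$. Our equation is $z_t=\tilde D\Delta z$, with $\tilde D$ smooth, positive and radial. It takes that form after the change of variable $\int_0^r\tilde D^{-1/2}$ and multiplication of $z$ by a positive factor.

Define
$$Q_{\rm out}(g)=\int g,\qquad Q_{\rm in}(g)=\|\mathcal Ng\|_\infty .$$
Since $\int g=c_N\lim_{|x|\to\infty}|x|^{N-2}\mathcal Ng$, both functionals are nonincreasing along the flow, and both satisfy $Q(g_1)\le e^{d(g_1,g_2)}Q(g_2)$.

**Lemma 5.1.** *Let $g,\psi\in\mathcal D$ be radial, with $T(g)\le T(\psi)$. If $g-\psi$ has type $(+,-)$, then $Q_{\rm out}(g)\le Q_{\rm out}(\psi)$. If it has type $(-,+)$, then $Q_{\rm in}(g)\le Q_{\rm in}(\psi)$.*

*Proof.* Suppose the conclusion fails, and let $z=\mathcal N(g-\psi)$.

In the first case, $\int_{B_r}(g-\psi)$ is nonnegative for all $r$ and has a positive limit. So $z\ge c\omega$.

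In the second case $z(0)>0$. The function $z$ is radially nondecreasing up to $r_0$ and superharmonic beyond, and it tends to zero. Again $z\ge c\omega$.

In both cases (C2) gives $T(g)>T(\psi)$, a contradiction. ∎

**Proposition 5.2.** *Assume that $u$ is radial, or that $m_s<m<m_c$. Then $u\le CU_{T,1,0}$ for $t$ near $T$.*

*Proof.* Let $t'=t+(1-\varrho)(T-t)$. By (2.4),
$$u^m(x,t')\le\frac{C\,Q_{\rm in}(u(t))}{T-t},\qquad u^m(x,t')\le\frac{C\,Q_{\rm out}(u(t))}{T-t}\,|x|^{2-N}.\tag{5.1}$$
The second bound holds for all $x$ if $u$ is radial. In general it holds for $|x|\ge4R_0$, because by (4.1) $W(x)$ is then at most the mean of $W$ over $\partial B_{|x|/2}$. It therefore suffices to prove
$$Q(u(t))\le C\,Q(U_{T,1,0}(t))\quad\text{for }Q=Q_{\rm out}\text{ and }Q=Q_{\rm in}.\tag{5.2}$$

**The radial case.** Let $\phi=\phi_{T,\ell,0}$. Let $\psi$ be the multiple of $\phi1_{\{r>\ell/K\}}$ (for $Q_{\rm out}$) or of $\phi1_{\{r<K\ell\}}$ (for $Q_{\rm in}$) that has extinction time $T$. Fix $K$ large. By (2.2) and (C2) the multiplier is near 1, and Corollary 3.4 applies to $\psi$ for every $\ell$.

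In the first case, $u(0)-\psi$ has type $(+,-)$ for large $\ell$. In the second, it has type $(-,+)$ for small $\ell$. By (Z1) and Lemma 5.1, $Q(u(t))\le Q(S_t\psi)$. This gives (5.2).

**The case $m_s<m<m_c$.** Here $\beta>0$. For $t_0$ near $T$ and large $\ell_0$, put
$$\theta_k=\varrho^k(T-t_0),\quad t_k=T-\theta_k,\quad h_k=t_{k+1}-t_k,\quad\ell_k=\varrho^{-\beta k}\ell_0,\quad\phi_k=\phi_{\theta_k,\ell_k,x_0}.$$
The $\phi_k$ lie on one King solution. The centre $x_0\in\overline B_{2R_0}$ is chosen in Step 1, and $Q(\phi_k)$ does not depend on it.

Fix $\eta\in(0,1)$ so small that
$$(1-\eta)(N+\kappa)>a+2,\qquad\eta(N+\kappa+\delta_0)\le\delta_0/2.\tag{5.3}$$
Define a window and one of its sides by
$$\mathcal W_k=\{\ell_k^{1-\eta}\le r\le\ell_k^{1+\eta}\},\qquad
\mathcal S_k=\begin{cases}\{r>\ell_k^{1+\eta}\}&\text{for }Q_{\rm out},\\ \{r<\ell_k^{1-\eta}\}&\text{for }Q_{\rm in}.\end{cases}$$
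We will fix a small $\varepsilon=\varepsilon(N,m)$ and then require $\ell_0\ge\ell_*$. The threshold $\ell_*$ depends on $u$ and $\varepsilon$, but not on $t_0$, $x_0$ or the number of steps.

*Step 1: initial position.* We can choose $t_0$ and $\ell_0\ge\ell_*$ so that, for every admissible centre,
$$Q(u(t_0))\le Q(\phi_0),\qquad u(t_0)\le\tfrac12\phi_0\ \text{ on }\mathcal W_0\cup\mathcal S_0.\tag{5.4}$$
For $Q_{\rm out}$, fix $t_0$ and take $\ell_0$ large, using $u\le C\langle x\rangle^{-N-\kappa}$ and (5.3). For $Q_{\rm in}$, fix $\ell_0$ and take $t_0$ near $T$, using (4.5).

We claim that $Q(u(t_k))\le2Q(\phi_k)$ for all $k$. By monotonicity of $Q$ in time, this implies (5.2). Suppose that $n\ge1$ is the first index at which the claim fails.

For $Q_{\rm out}$ take $x_0=0$. For $Q_{\rm in}$ let $x_0$ be a maximum point of $W(t_n)$; by (4.1) there is one in $\overline B_{2R_0}$. With $\bar u_k=\bar u(t_k)$, in both cases
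$$Q(\bar u_n)=Q(u(t_n))>2Q(\phi_n).\tag{5.5}$$
By (5.1) and the minimality of $n$,
$$\bar u_k\le C\phi_k\ \text{ on }\mathcal S_k,\qquad1\le k\le n.\tag{5.6}$$

*Step 2: comparison functions with an exact sign pattern.* For $\sigma\in[1-2\varepsilon,1+2\varepsilon]$ let $\psi_0=\sigma^\mu\phi_01_{\mathcal W_0\cup\mathcal S_0}$. Define recursively
$$\psi_{k+1}=\begin{cases}\big(S_{h_k}\psi_k+\bar u_{k+1}-S_{h_k}\bar u_k\big)_+&\text{on }\mathcal W_{k+1},\\ \bar u_{k+1}&\text{on }\mathcal S_{k+1},\\0&\text{elsewhere.}\end{cases}$$
These functions are radial about $x_0$. Each depends continuously on $\sigma$ in $L^1$, under a bound $C_k\omega^{1/m}$.

Every difference $\bar u_k-\psi_k$ has type $(+,-)$ for $Q_{\rm out}$, and type $(-,+)$ for $Q_{\rm in}$. For $k=0$ this follows from (5.4). For the induction step, note that on the window
$$\bar u_{k+1}-\psi_{k+1}=\min\big(S_{h_k}\bar u_k-S_{h_k}\psi_k,\ \bar u_{k+1}\big),$$
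which has the required type by (Z1). The difference is zero on $\mathcal S_{k+1}$ and nonnegative on the other side of the window. Both are compatible with that type.

*Step 3: the errors are small.* Suppose $k<n$ and $d(\psi_k,\phi_k)\le C\varepsilon$. By Proposition 3.2(a), $\frac12\phi_{k+1}\le S_{h_k}\psi_k\le2\phi_{k+1}$.

On $\mathcal W_{k+1}$, Lemma 4.3 and (5.3) give, with $\ell=\ell_{k+1}$,
$$\frac{|\psi_{k+1}-S_{h_k}\psi_k|}{\phi_{k+1}}\le Cr^{-\delta_0}(\ell/r)^{a+2}\langle r/\ell\rangle^{N+\kappa}\le C\ell^{-\delta_0/2}.$$
Outside the window this ratio is bounded, by (5.6). Hence (2.2) gives
$$e_k:=d(\psi_{k+1},S_{h_k}\psi_k)\le C\ell_k^{-c},\tag{5.7}$$
with $C,c>0$ independent of $k,n,t_0,x_0$ and $\ell_0$. The sum of these bounds over all $k$ is $O(\ell_0^{-c})$. Choose $\ell_*$ so that this sum, and the truncation error $d(\psi_0,\sigma^\mu\phi_0)$, are much smaller than $\varepsilon$.

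*Step 4: shooting.* Put $\vartheta_k(\sigma)=T(\psi_k)/\theta_k-1$, a continuous function of $\sigma$. We construct closed intervals $I_0\supset\dots\supset I_n$ such that $\vartheta_k(I_k)=[-\varepsilon,\varepsilon]$ and, for $\sigma\in I_k$, the functions $\psi_0,\dots,\psi_k$ form a chain satisfying (5.7).

The interval $I_0$ exists because $\vartheta_0=\sigma-1+O(\ell_0^{-c})$.

Given $I_k$, Lemma 3.3 yields
$$d(\psi_k,\phi_k)\le C\varepsilon\quad\text{on }I_k,\qquad C=C(N,m).\tag{5.8}$$
If $k<n$, Step 3 applies. Since $T(S_{h_k}\psi_k)=\theta_{k+1}+\theta_k\vartheta_k$, (C2) gives
$$\vartheta_{k+1}=\vartheta_k/\varrho+O(e_k).$$
So $\vartheta_{k+1}(I_k)\supset[-\varepsilon,\varepsilon]$, and a closed subinterval $I_{k+1}$ is mapped exactly onto $[-\varepsilon,\varepsilon]$.

Finally choose $\sigma\in I_n$ with $\vartheta_n=0$. By (C3), $T(\bar u_n)\le\theta_n=T(\psi_n)$. Step 2, Lemma 5.1 and (5.8) give
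$$Q(\bar u_n)\le Q(\psi_n)\le e^{C\varepsilon}Q(\phi_n)<2Q(\phi_n).$$
This contradicts (5.5). ∎

## 6. Proofs of Theorems 1 and 2

Assume that $u$ is radial or that $m_s<m<m_c$. By Lemma 2.2 we may take its data in $\mathcal D$. For small $\theta>0$, the functions
$$u^\theta(x,t)=\theta^{-\alpha}u\big(\theta^{-\beta}x,\,T-\theta(1-t)\big)$$
solve (1.1) and have extinction time 1. By Proposition 5.2, $u^\theta\le CU_{1,1,0}$ on time intervals that exhaust $(-\infty,1)$.

By (F3), every sequence $\theta_j\to0$ has a subsequence along which $u^{\theta_j}$ converges locally uniformly. Let $\Omega$ be the set of all such limits. It has the following properties.

- At each time, the potentials divided by $\omega$ converge uniformly. By (C2), every limit is therefore nonzero and has extinction time exactly 1, and the convergence holds in $d$.
- Every limit is radial. For $m>m_s$ this follows from (4.1), because $\theta^\beta R_0\to0$.
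- Limits of rescalings of an element of $\Omega$ again lie in $\Omega$, by a diagonal argument.

We show that $\Omega$ contains a King solution, by a zero-number argument of the classical kind. Take $\tilde u\in\Omega$ and consider the bounded function
$$q(t)=(1-t)^{-\nu}\mathcal N\tilde u(0,t).$$
For $U_{1,\lambda,0}$ this quantity is the constant $\lambda^{-a}G(0)$.

Suppose $q$ has no limit as $t\uparrow1$. Then for all $\lambda$ in some interval, $z=\mathcal N(\tilde u-U_{1,\lambda,0})$ vanishes at $r=0$ at a sequence of times tending to 1. Choose such a $\lambda$ for which the two solutions have different masses at $t=0$.

Then $z\ne0$ for large $r$ and $t$ near $0$. By (Z2), $z(\cdot,0)$ has finitely many sign changes. The function $z(\cdot,t)$ never vanishes identically, since otherwise $q$ would be eventually constant. At each time with $z(0,t)=0$, choose $\rho$ with $z(\rho,t)\neq0$, and apply (Z2) on $[0,\rho]$ and (Z1) on $(\rho,\infty)$. The total number of sign changes drops across each such time and never increases. This is impossible.

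So $q$ has a limit $q_\infty$. Let $\hat u\in\Omega$ be a limit of rescalings of $\tilde u$. Its function $q$ is identically $q_\infty$, and $q_\infty>0$ because $\hat u\ne0$. Choose $\lambda$ with $\lambda^{-a}G(0)=q_\infty$. Then $\mathcal N(\hat u-U_{1,\lambda,0})$ vanishes at $r=0$ for all times. By (Z2) it vanishes identically.

Thus $U_{1,\lambda,0}\in\Omega$. By the invariance of $d$, along some sequence $\theta_j\to0$,
$$d\big(u(T-\theta_j),U_{T,\lambda,0}(T-\theta_j)\big)\to0 .$$
Corollary 3.4 gives (1.2). This proves Theorem 1 and the assertion about radial data in Theorem 2.

For openness, suppose $S_tu_0$ is asymptotic to a King solution. Then $d(S_tu_0,\phi_P)<\varepsilon_*$ for some $t>0$ and some $P$. By Lemma 2.2 the same holds for all data near $u_0$ in $\mathcal X$, and Corollary 3.4 applies to them. ∎

## 7. Proof of Theorem 3

Now $\beta<0$, and constants may depend on $n$. Let $\mathcal R$ be the rotation by $2\pi/n$ in the $(x_1,x_2)$-plane. Write
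$$g^i=g\circ\mathcal R^{-i},\qquad\Sigma g=\sum_{i=0}^{n-1}g^i,\qquad\mathbf e=(1,0,\dots,0).$$
Fix a small $\rho>0$ and a smooth $\chi$ with $0\le\chi\le1$ and $\Sigma\chi=1$, such that $\chi=1$ on $B_{2\rho}(\mathbf e)$ and $\chi=1/n$ outside a compact set. Put $\gamma=\min(1,\kappa/2)$.

**Lemma 7.1.** *Let $\phi=\phi_{\theta,\ell,\xi}$ with $|\xi-\mathbf e|\le\rho$. Suppose $T(\psi)=\theta$, $\psi\le K\phi$, and $d(\psi,\phi)$ is smaller than a constant depending on $N$ and $m$. Put $h=(1-\varrho)\theta$ and $\psi'=\chi S_h\Sigma\psi$. If $\ell\le\ell(K)$, then*
$$\Sigma\mathcal NS_t\psi\le\mathcal NS_t\Sigma\psi\le(1+C_K\ell^\gamma)\,\Sigma\mathcal NS_t\psi\qquad(0\le t\le h),\tag{7.1}$$
$$\Sigma\psi'=S_h\Sigma\psi,\qquad\psi'\le C\phi,\qquad d(\psi',S_h\psi)\le C_K\ell^\gamma,\tag{7.2}$$
*where $C$ is independent of $K$.*

*Proof.* Normalize $\theta=1$. Let $u=S_t\Sigma\psi$ and $w=S_t\psi$. By comparison, $w\le C_K\phi$. For $0\le t\le h$,
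$$\mathcal Nw\asymp\mathcal N\phi\asymp\phi^m\asymp\ell^b(\ell+|x-\xi|)^{2-N}\ge c\ell^b\omega .$$

At each point, all but at most one of the functions $(w^i)^m$ are bounded by $C_K\ell^b\omega$. With $y=(x-\xi)/\ell$ we have $\ell^b\omega\le C(\ell\langle y\rangle)^\gamma\phi^m$. The mean value theorem therefore gives
$$(\Sigma w^m)^{1/m}-\Sigma w\le C_K\ell^b\omega\,\Sigma\phi^{1-m}\le g:=C_K'\ell^\gamma\,\Sigma\big(\langle y\rangle^\gamma\phi\big).$$
So $\Sigma\mathcal Nw+\mathcal Ng$ is a supersolution of (2.3). The function $\Sigma\mathcal Nw$ is a subsolution, because $\Sigma w^m\geq(\Sigma w)^m$. By (2.1), $\mathcal Ng\le C_K\ell^\gamma\Sigma\mathcal N\phi$. Lemma 2.1 now gives (7.1).

The first claim in (7.2) holds because $u$ is $\mathcal R$-invariant. By (2.4), $u(h)^m\le C\Sigma\mathcal N\psi\le C\Sigma\phi^m$. On the support of $\chi$ we have $\phi^i\le C\phi$ for all $i$. This proves the second claim.

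For the third, put $z=\mathcal N(u-\Sigma w)$ at time $h$. Then
$$\psi'-w=-\chi\Delta z+\Big[(\chi-1)w+\chi\sum_{i\ne0}w^i\Big].$$
The bracket is $O(\ell^{b+\kappa}\omega^{1/m})$, so its potential is $O(\ell^\kappa\mathcal N\phi)$. Moreover
$$\mathcal N(-\chi\Delta z)=\chi z+\mathcal N\big(2\nabla\cdot(z\nabla\chi)-z\Delta\chi\big).$$
By (7.1), $\chi z=O(\ell^\gamma\mathcal N\phi)$, and $z=O(\ell^{b+\gamma})$ on the compact support of $\nabla\chi$. So the last term is $O(\ell^{b+\gamma}\omega)=O(\ell^\gamma\mathcal N\phi)$. ∎

Fix a small $\varepsilon$, and then a very small $\lambda_0$. By (2.2), cutting off $\phi_{1,\lambda_0,\mathbf e}$ gives $\psi_0\in C_c^\infty$ with $d(\psi_0,\phi_{1,\lambda_0,\mathbf e})\le\varepsilon/2$. Let $u=S_t\Sigma\psi_0$, and define
$$T_k=T(\psi_k),\qquad h_k=(1-\varrho)T_k,\qquad\psi_{k+1}=\chi S_{h_k}\Sigma\psi_k .$$

We apply Lemmas 3.3 and 7.1 alternately. Suppose that the errors before step $k$ sum to at most $\varepsilon/2$. Lemma 3.3 provides $\phi_k=U_{T_k,\lambda_0,\xi_k}(0)$ with $d(\psi_k,\phi_k)\le C\varepsilon$. Its length scale $\ell_k$ and its centre satisfy
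$$\ell_k\le C\lambda_0(2\varrho)^{|\beta|k},\qquad|\xi_k-\mathbf e|\le C\varepsilon\lambda_0\le\rho .$$
Since $\phi_{k-1}\le C\phi_k$, the second bound in (7.2) gives $\psi_k\le K\phi_k$ for a fixed $K$. Lemma 7.1 then gives $e_k\le C\ell_k^\gamma$. For small $\lambda_0$ these bounds sum to less than $\varepsilon/2$, which closes the induction.

The errors decay geometrically. By Lemma 3.3, so does $d(\psi_k,U_{T_k,\lambda,\xi}(0))$, for some $\lambda$ and some $\xi$ with $|\xi-\mathbf e|\le\rho$.

Put $t_k=\sum_{j<k}h_j$ and $T=\lim t_k$. Then $u(t_k)=\Sigma\psi_k$. Since $T_{k+1}=\varrho T_k(1+O(e_k))$, the ratio $(T-t_k)/T_k$ tends to 1 geometrically. Let $U=U_{T,\lambda,\xi}$. By (7.1) and (C2), for some $\delta'>0$,
$$\mathcal Nu(t)=\big(1+O((T-t)^{2\delta'})\big)\,\Sigma\mathcal NU(t)$$
uniformly in $\mathbb R^N$. In particular $T$ is the extinction time of $u$. Applying (2.4) with $h=(T-t)^{1+\delta'}$ gives
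$$u^m=\big(1+O((T-t)^{\delta'})\big)\,\Sigma U^m .$$
This is Theorem 3, with $\xi^i=\mathcal R^i\xi$. ∎
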